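\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{parskip}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\odd}{\mathrm{odd}}
\newcommand{\even}{\mathrm{even}}

\begin{document}
\title[Stable limit theorems for the discrepancy]{Stable limit theorems for the discrepancy of $(n\alpha)$ via mixing of all orders}
\author{Claude}
\date{Autonomous unpublished manuscript}
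\keywords{Discrepancy, stable law, continued fractions, mixing of all orders, random toral automorphisms.}
\subjclass{Primary: 11K38, 60F05 Secondary: 11K50, 37H12, 37A25}
\maketitle
\begingroup
\leftskip4em
\rightskip\leftskip
\begin{small}
\paragraph*{Abstract}
We determine the limiting distribution of the discrepancy $D_N$ of the sequence $(n\alpha)$ for random $\alpha$. Kesten proved in 1964 that $D_N$ is asymptotic in measure to $\frac{2}{\pi^2}\log N\log\log N$. We show that the remainder, divided by $\log N$, converges to a totally skewed stable law of index one, with explicit scale and shift. We also find the limit laws of the star discrepancy, of $\max_{n\le N}D_n$, and of the extreme values of the local discrepancy of an interval of any irrational length. This settles open problems stated by Borda. The main tool is an estimate on mixing of all orders for a random composition of toral automorphisms, valid outside a sparse set of bad pairs of times.
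\end{small}
\par
\endgroup

\part{Results}

\section{Introduction}

The sequence $(n\alpha)$ modulo one is the first example in the theory of uniform distribution. How evenly its first $N$ terms are spread is measured by the discrepancy
\[
D_N=D_N(\alpha)=\sup_{I\subset[0,1]\text{ an interval}}\Big|\#\{1\le n\le N:\{n\alpha\}\in I\}-N|I|\Big|.
\]
For a fixed irrational $\alpha$, the size of $D_N$ follows the continued fraction of $\alpha$ and changes erratically with $N$. Definite laws appear once $\alpha$ is drawn at random. The almost sure order of magnitude goes back to Khintchine \cite{Kh}, and was extended to higher dimensions by Beck \cite{Beck}.

For a single interval, limit theorems have long been known. Kesten \cite{K60,K62} showed that if $\alpha$ and the starting point of the orbit are both random, then the counting error divided by $\log N$ tends to a Cauchy law. Dolgopyat and Fayad \cite{DFbox} proved a version for random boxes in higher dimensions, and Dolgopyat and Sarig \cite{DS} one in which the time is random.

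The supremum over all intervals is less well understood. Kesten \cite{K64} proved that
\begin{equation}\label{kesten}
\frac{D_N}{\log N\log\log N}\to\frac{2}{\pi^2}\quad\text{and}\quad\frac{\max_{n\le N}D_n}{\log N\log\log N}\to\frac{3}{\pi^2}\quad\text{in measure}.
\end{equation}
Dolgopyat and Fayad \cite[Section 3.2]{DFsurvey} ask whether the discrepancy in dimension $d$, divided by $(\log N)^d$, converges in distribution. For $d=1$ a centring is needed because of \eqref{kesten}, and Borda \cite[Section 2]{B1} states as an open problem whether
\begin{equation}\label{problem}
\frac{D_N-\frac{2}{\pi^2}\log N\log\log N}{\log N}\quad\text{and}\quad\frac{\max_{n\le N}D_n-\frac{3}{\pi^2}\log N\log\log N}{\log N}
\end{equation}
have nondegenerate limit distributions.

The closest results known to us are also due to Borda. He found stable limit laws for the maximum and the minimum over $n\le N$ of the sawtooth sum \cite{B2}, and of the counting error of one fixed interval $[0,r]$ with $r$ rational \cite{B1}. In \cite{B1} he asks whether the latter result holds for irrational $r$.

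Our goal is to answer these questions. Theorems \ref{mainthm} and \ref{maxthm} show that both quantities in \eqref{problem} converge to totally skewed stable laws of index one. Theorem \ref{localthm} treats every irrational $r$.

The method comes from random dynamical systems. Mixing of all orders yields limit theorems through the method of moments \cite{BG,DFL}. Auer \cite{Auer} showed that, for random compositions of possibly invertible maps, it is enough to have mixing for tuples of times without \emph{bad pairs}. The other tuples are sparse, and can be discarded by counting. We use this idea to overcome two difficulties.

\textbf{(A) Phases tied to the environment.}
The discrepancy is a sum of partial quotients $a_k$, weighted by phases $\theta_k$ that evolve under toral automorphisms driven by the Gauss map. The initial phase is $N\alpha$. It is a function of the environment, so the theorems of \cite{Auer} do not apply as they stand. Moreover, $\theta_k$ is essentially decided by partial quotients with indices far beyond $k$. This creates a new kind of bad pair, in which the two times are far apart.

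\textbf{(B) Absence of integrability.}
The partial quotients have infinite mean, so $D_N$ exceeds its own fluctuations by a factor $\log\log N$. The asymptotic independence of phases such as $\theta_k$ is used in some form in \cite{K60,K64,DFbox}. Here it has to hold for partial quotients of all sizes at once, with errors small enough to survive this factor. Theorem \ref{mixthm} gives errors smaller than any power of $\log N$.

\textbf{Future directions.}
The shift in Theorem \ref{maxthm} involves a constant defined by an ergodic limit, for which we have no closed form. Our arguments rely on continued fractions, and we make no claim about dimensions $d\ge2$.

Section \ref{setsec} fixes the notation and gives an explicit formula for the discrepancy. Section \ref{mixsec} states the mixing estimate, and Sections \ref{mainsec} and \ref{maxsec} state the limit theorems. The proofs follow, in the same order, in Sections \ref{formulaproof}--\ref{maxproof}.

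\section{Setting and notation}\label{setsec}

Let $\alpha\in(0,1)$ be irrational. For $N\ge0$ and $x\in[0,1]$ put
\[
\Delta_N(x)=\#\{1\le n\le N:\{n\alpha\}<x\}-Nx,\qquad D_N^\pm=\sup_{x}\big(\pm\Delta_N(x)\big).
\]
Then $D_N=D_N^++D_N^-$, and the star discrepancy is $D_N^*=\max(D_N^+,D_N^-)$. We write $M_N=\max_{0\le n\le N}D_n$.

Let $\alpha=[0;a_1,a_2,\dots]$ have convergents $p_k/q_k$, with $(p_{-1},q_{-1})=(1,0)$ and $(p_0,q_0)=(0,1)$. For $k\ge0$ put
\[
\alpha_k=[0;a_{k+1},a_{k+2},\dots],\qquad\beta_k=|q_{k-1}\alpha-p_{k-1}|,\qquad d_k=(-1)^{k-1}q_{k-1}.
\]
Thus $\beta_0=1$, $\beta_1=\alpha$, $d_0=0$, $d_1=1$, and $\beta_k\equiv d_k\alpha$ modulo one. Both $(\beta_k)$ and $(d_k)$ are annihilated by the operator
\[
(\cL v)_k=a_kv_k+v_{k+1}-v_{k-1},\qquad k\ge1.
\]
We will often use the elementary facts
\begin{equation}\label{cf}
\frac1{2q_k}\le\beta_k\le\frac1{q_k},\qquad q_{k+2}\ge2q_k,\qquad\sum_{k>m}a_k\beta_k=\beta_m+\beta_{m+1},\qquad\sum_{k\le m}a_kq_{k-1}\le2q_m.
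\end{equation}
The points $n\alpha$ with $0\le n<q_m$ are $(2q_m)^{-1}$-separated and $2q_m^{-1}$-dense in $\T=\R/\Z$.

Given $N$, define
\[
\theta_k=\{N\beta_k\},\qquad X_k=a_k\theta_k(1-\theta_k),\qquad Y_k=\theta_k(\theta_{k+1}-\theta_{k-1}).
\]

\begin{proposition}[Explicit formula]\label{formula}
For all irrational $\alpha$ and all $N\ge0$, with absolute implied constants and sums over $k\ge1$,
\[
D_N^+=\sum_{k\ \odd}(X_k-Y_k)+O(1),\qquad D_N^-=\sum_{k\ \even}(X_k-Y_k)+O(1),\qquad D_N=\sum_{k}X_k+O(1).
\]
\end{proposition}

Formulas of this type are due to Schoissengeier \cite{S84,S86} and to Ro\c{c}adas and Schoissengeier \cite{RS}. We claim no novelty for Proposition \ref{formula}, and prove it in order to have the exact form that we need.

Let $\P$ be the Gauss measure, with density $1/((1+\alpha)\log2)$, and let $\lambda=\pi^2/(12\log2)$. We quote two results from the metric theory of continued fractions. The first is $\psi$-mixing \cite[Section 1.3]{IK}: if $E$ is determined by $a_1,\dots,a_k$ and $E'$ by $a_{k+n},a_{k+n+1},\dots$, where $n\ge1$, then
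\begin{equation}\label{psi}
|\P(E\cap E')-\P(E)\P(E')|\le Ce^{-cn}\,\P(E)\P(E').
\end{equation}
In particular, for distinct indices $k_i$ and nonnegative functions $h_i$,
\begin{equation}\label{quasi}
\int\prod_{i=1}^mh_i(a_{k_i})\dd\P\le C^m\prod_{i=1}^m\int h_i(a_1)\dd\P.
\end{equation}
The second \cite{FV} is that $\int q_k^s\dd\P\asymp e^{kB(s)}$, uniformly in $k$ and in small real $s$, where $B$ is analytic, $B(0)=0$ and $B'(0)=\lambda$.

Throughout, $N\to\infty$ and
\[
L=\log N,\qquad g=L^{3/4},\qquad K=\lfloor L/\lambda-2g\rfloor,\qquad K'=\lceil L/\lambda+g\rceil.
\]
Call an index $k$ \emph{regular} if $|\log q_k-\lambda k|\le L^{2/3}$. Markov's inequality, with $s$ a small multiple of $\pm L^{-1/3}$, gives
\begin{equation}\label{regular}
\P(k\text{ is not regular})\le Ce^{-cL^{1/3}}\qquad\text{for }k\le2L/\lambda.
\end{equation}

We use the following conventions.
\begin{itemize}
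\item $C,c>0$ denote constants that may change from line to line, and $x\ll y$ means $x=O(y)$.
\item $e(x)=e^{2\pi ix}$, $\|x\|$ is the distance from $x$ to $\Z$, and $\gamma$ is Euler's constant.
\item $o_{\P}(L)$ denotes a random variable that tends to zero in probability after division by $L$. This notion is inherited by every measure absolutely continuous with respect to $\P$.
\item $\cS,\cS_1,\cS_2$ are independent stable random variables with characteristic function
\[
\tau\mapsto\exp\Big(-|\tau|-\frac{2i}{\pi}\tau\log|\tau|\Big).
\]
\end{itemize}

\section{Mixing of all orders}\label{mixsec}

Put $w_k=(\theta_k,\theta_{k+1})\in\T^2$. Since $\cL\beta=0$,
\[
w_k=T_{a_k}w_{k-1},\qquad\text{where }T_a(u,v)=(v,u-av).
\]
So $(w_k)$ is an orbit of a random composition of toral automorphisms, started at $w_0=(0,N\alpha)$.

The following heuristic explains which times are bad. As a function of $\alpha$, the digit $a_k$ varies on the scale $q_k^{-2}\approx e^{-2\lambda k}$. The phase $w_k$ varies on the much finer scale $(Nq_k)^{-1}\approx e^{-2\lambda k^*}$, where
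\[
k^*=\frac{k+L/\lambda}{2}.
\]
We should therefore not expect $w_k$ to decouple from the digits with indices near $k^*$. Note that $k^*\ge k+g$ for $k\le K$.

\begin{definition}
A pair $k<k'$ is bad if $k'-k<g$ or $|k'-k^*|<g$. A tuple $1\le k_1<\dots<k_m\le K$ is admissible if $k_1\ge g$ and it contains no bad pair.
\end{definition}

Each index forms a bad pair with $O(g)$ larger ones. Hence
\begin{equation}\label{count}
\#\{\text{increasing $m$-tuples in $[1,K]$ that are not admissible}\}\ll_m L^{m-1/4}.
\end{equation}
For a function $F:\mathbb{N}\times\T^2\to\mathbb{C}$ write
\[
\|F\|=\sup_a\big(\|F(a,\cdot)\|_\infty+\operatorname{Lip}F(a,\cdot)\big),\qquad\bar F=\iint F(a_1(\alpha),w)\dd w\dd\P(\alpha).
\]

\begin{theorem}[Mixing of all orders]\label{mixthm}
Let $m\ge1$ and $A>0$, and let $\rho$ be a bounded function of finitely many partial quotients. For every admissible tuple and all $F_1,\dots,F_m$,
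\[
\Big|\int\rho\prod_{j=1}^mF_j(a_{k_j},w_{k_j})\dd\P-\int\rho\dd\P\prod_{j=1}^m\bar F_j\Big|\ll L^{-A}\prod_{j=1}^m\|F_j\|,
\]
where the implied constant depends only on $m$, $A$ and $\rho$.
\end{theorem}

\section{The limit theorem for the discrepancy}\label{mainsec}

From now on, $\alpha$ is distributed according to an arbitrary absolutely continuous probability measure $\mu$ on $(0,1)$, and $\Rightarrow$ denotes convergence in distribution. Put
\[
A_N=\frac{L}{\pi^2}\Big(\log L+\frac53-\gamma-\log2\pi\Big).
\]

\begin{theorem}\label{mainthm}
As $N\to\infty$,
\begin{equation}\label{joint}
\frac{2\pi}{L}\big(D_N^+-A_N,\ D_N^--A_N\big)\Rightarrow(\cS_1,\cS_2).
\end{equation}
Consequently $\frac{2\pi}{L}(D_N^*-A_N)\Rightarrow\max(\cS_1,\cS_2)$, and
\begin{equation}\label{main}
\frac{D_N-\frac2{\pi^2}\log N\log\log N}{\log N}\Rightarrow\frac1\pi\cS+\frac2{\pi^2}\Big(\frac53-\gamma-\log\pi\Big).
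\end{equation}
\end{theorem}

\section{The limit theorems for running maxima}\label{maxsec}

For $m\ge1$ let
\[
\mathcal{E}_m(\alpha)=\min\sum_{k=1}^ma_k\Big\|u_k-\frac12\Big\|^2,\qquad\kappa=\sup_{m\ge1}\frac1m\int\mathcal{E}_m\dd\P.
\]
The minimum is over all $u_0,\dots,u_{m+1}\in\T$ such that $(\cL u)_k=0$ in $\T$ for $1\le k\le m$. We will see that $0\le\kappa\le\frac14$.

\begin{theorem}\label{maxthm}
As $N\to\infty$,
\[
\frac{M_N-\frac3{\pi^2}\log N\log\log N}{\log N}\Rightarrow\frac3{2\pi}\cS+\frac3{\pi^2}\Big(\log\frac6\pi-\gamma\Big)-\frac\kappa\lambda.
\]
The convergence holds jointly with \eqref{joint}.
\end{theorem}

For a fixed interval of irrational length, the limit and the centring are those of \eqref{joint}. No Diophantine condition is needed.

\begin{theorem}\label{localthm}
For every irrational $r\in(0,1)$, as $N\to\infty$,
\[
\frac{2\pi}{L}\Big(\max_{n\le N}\Delta_n(r)-A_N,\ -\min_{n\le N}\Delta_n(r)-A_N\Big)\Rightarrow(\cS_1,\cS_2).
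\]
\end{theorem}

\begin{remark}
For rational $r$, the centring in \cite{B1} contains an average of $\theta(1-\theta)\log(\theta(1-\theta))$ over fractions $\theta$ with the same denominator as $r$. Replacing that average by the integral over $[0,1]$, which is $-\frac5{18}$, gives exactly $A_N$.
\end{remark}

\part{Proofs}

\section{Proof of the explicit formula}\label{formulaproof}

The case $N=0$ is trivial, so let $N\ge1$. Put $\psi(x)=\{x\}-\frac12$ and $S_N(x)=\sum_{n=1}^N\psi(x+n\alpha)$. Then
\begin{equation}\label{saw}
\Delta_N(x)=S_N(-x)-S_N(0).
\end{equation}
Call $x$ \emph{generic} if $x+n\alpha\notin\Z$ for $1\le n\le N$. The point $0$ is generic. Since $S_N$ is right-continuous, its supremum and infimum may be taken over generic points.

Fix an odd $m$ with $N\beta_{m-1}<1$. By \eqref{cf}, the terms with $k>m$ contribute $O(1)$ to the sums in Proposition \ref{formula}. In this section all sums run over $1\le k\le m$ unless indicated otherwise.

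\begin{lemma}\label{digitlem}
Let $x$ be generic, and put $\xi_k=\{d_kx\}$, $\eta_k=\{d_kx+N\beta_k\}$, $\delta=\eta-\xi$, $c=\cL\xi$ and $c'=\cL\eta$. Then $c_k,c_k'\in\{0,\dots,a_k\}$, and
\[
S_N(x)=\frac12\sum_k(-1)^{k-1}\delta_k(c_k+c_k'-a_k)+O(1).
\]
\end{lemma}
\begin{proof}
The numbers $c_k,c_k'$ are integers because $\cL d=\cL\beta=0$, and they lie in $(-1,a_k+1)$.

On $\R^{m+2}$ consider the quadratic form
\[
\mathcal{Q}(v)=\frac12\sum_{k=1}^m(-1)^{k-1}a_kv_k^2+\sum_{k=0}^m(-1)^{k-1}v_kv_{k+1}.
\]
Its partial derivatives are $\partial_0\mathcal{Q}=-v_1$, $\partial_{m+1}\mathcal{Q}=v_m$, and $\partial_k\mathcal{Q}=(-1)^{k-1}(\cL v)_k$ for $1\le k\le m$. Let $u_k(t)=d_kx+t\beta_k$, so that $u_0=t$ and $u_1=x+t\alpha$. Put $v(t)=(\psi(u_k(t)))_{0\le k\le m+1}$ and $H(t)=\mathcal{Q}(v(t))$. This function is right-continuous, and between its jumps
\[
H'(t)=\nabla\mathcal{Q}(v(t))\cdot\beta=\nabla\mathcal{Q}(\beta)\cdot v(t)=-\beta_1\psi(t)+\beta_m\psi(u_{m+1}(t)).
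\]
The integral of the right side over $[0,N]$ is $O(1)$.

For $0<t\le N$, two consecutive $u_k(t)$ are never both integers. Otherwise $u_0$ and $u_1$ would be integers too, and $x$ would not be generic. So the jumps caused by different indices simply add up. When $u_k$ passes through an integer, $v_k$ jumps from $\frac12$ to $-\frac12$, with the following effect on $H$.
\begin{itemize}
\item If $1\le k\le m$, the jump is $\pm(\psi(u_{k+1})-\psi(u_{k-1}))$. This vanishes, since $u_{k+1}-u_{k-1}=-a_ku_k\in\Z$.
\item If $k=0$, then $t=n$ is an integer and the jump is $\psi(x+n\alpha)$.
\item The case $k=m+1$ occurs at most once, and the jump is at most $\frac12$ in size.
\end{itemize}
Hence $S_N(x)=H(N)-H(0)+O(1)$. Finally, $H(N)-H(0)=\nabla\mathcal{Q}(\sigma)\cdot\delta$ with $\sigma_k=\frac12(\xi_k+\eta_k-1)$, and $(\cL\sigma)_k=\frac12(c_k+c_k'-a_k)$. The indices $0$ and $m+1$ contribute $O(1)$.
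\end{proof}

\begin{proof}[Proof of Proposition \ref{formula}]
(i) We first bound $S_N$ from above. Since $c_k,c_k'\in[0,a_k]$, we have $|c_k+c_k'-a_k|\le a_k-|c_k'-c_k|$. Also $\delta_k\in\{\theta_k,\theta_k-1\}$, so $|\delta_k|(1-|\delta_k|)=\theta_k(1-\theta_k)$. Therefore
\begin{equation}\label{termwise}
(-1)^{k-1}\delta_k(c_k+c_k'-a_k)\le a_k|\delta_k|-\delta_k(c_k'-c_k)=X_k-\delta_k(\delta_{k+1}-\delta_{k-1}).
\end{equation}
The last terms telescope, so $\sup S_N\le\frac12\sum X_k+O(1)$. Direct substitution shows that \eqref{termwise} is an equality in each of the cases
\begin{equation}\label{cases}
\begin{aligned}
&k\text{ odd:}&&(\delta_k>0,\ c_k'=a_k)\quad\text{or}\quad(\delta_k<0,\ c_k'=0),\\
&k\text{ even:}&&(\delta_k>0,\ c_k=0)\quad\text{or}\quad(\delta_k<0,\ c_k=a_k).
\end{aligned}
\end{equation}

(ii) To construct a point satisfying \eqref{cases}, we need a minimum principle. Let $y\in\R^{m+2}$. If $\cL y$ vanishes at $k\pm1$, then solving for $y_{k\pm1}$ gives
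\[
(\cL y)_k=a_ky_k+\frac{y_k-y_{k+2}}{a_{k+1}}+\frac{y_k-y_{k-2}}{a_{k-1}}.
\]
For $k=1$ the last term is to be replaced by $-y_0$, and for $k=m$ the middle one by $y_{m+1}$. Looking at a negative minimum over the indices of one parity, we obtain two statements.
\begin{itemize}
\item[(a)] Suppose $\cL y=0$ at even indices, $\cL y\ge0$ at odd indices, $y_0=0$ and $(\cL y)_m\ge y_{m+1}$. Then $y\ge0$ at odd indices.
\item[(b)] Suppose $\cL y=0$ at odd indices, $\cL y\ge0$ at even indices and $y_0,y_{m+1}\ge0$. Then $y\ge0$ at even indices.
\end{itemize}

(iii) Let $b=\cL\theta$. Then $b_k\in\{0,\dots,a_k\}$, and $b_m=0$ by the choice of $m$. For $0<\tau<1-\theta_{m+1}$, let $v$ solve
\[
\cL v=(a-b)\one_{\odd}\quad\text{on }\{1,\dots,m\},\qquad v_0=0,\qquad v_{m+1}=\tau.
\]
The solution exists and is unique, because
\begin{equation}\label{energy}
\sum_ky_k(\cL y)_k=\sum_ka_ky_k^2\qquad\text{whenever }y_0=y_{m+1}=0.
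\end{equation}
Since $\cL v$ is integer valued, $v_k\equiv d_kx$ modulo one, where $x=v_1$. The point $x$ is a nonconstant affine function of $\tau$, so we may choose $\tau$ with $x\notin\mathbb{Q}+\mathbb{Q}\alpha$. Then $x$ is generic, and neither $v_k$ nor $v_k+\theta_k$ is an integer for $k\ge1$.

Note that $\cL\one_{\odd}=a\one_{\odd}$ and $\cL\one_{\even}=a\one_{\even}$. Applying (a) to $v$ and to $\one_{\odd}-v$ shows that $0\le v_k\le1$ for odd $k$. The sequence $v'=v+\theta-\one_{\odd}$ satisfies $\cL v'=b\one_{\even}$. Applying (b) to $v'$ and to $\one_{\even}-v'$ shows that $0\le v_k+\theta_k\le1$ for even $k$. Thus
\[
\xi_k=v_k\quad(k\text{ odd}),\qquad\eta_k=v_k+\theta_k\quad(k\text{ even},\ 0\le k\le m+1).
\]

Let $k$ be odd, so that $(\cL(v+\theta))_k=a_k$. Either $\eta_k=v_k+\theta_k$, and then $\delta_k>0$ and $c_k'=a_k$; or $\eta_k=v_k+\theta_k-1$, and then $\delta_k<0$ and $c_k'=0$. Let $k$ be even, so that $(\cL v)_k=0$. Either $\xi_k=v_k$, and then $\delta_k>0$ and $c_k=0$; or $\xi_k=v_k+1$, and then $\delta_k<0$ and $c_k=a_k$. Hence \eqref{cases} holds for every $k$, and $\sup S_N=\frac12\sum X_k+O(1)$.

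(iv) For generic $x$ we have $S_N(-x-(N+1)\alpha)=-S_N(x)$, so $\inf S_N=-\sup S_N$. At $x=0$, Lemma \ref{digitlem} applies with $\xi=0$ and $\eta=\theta$. Since $\theta_k(a_k-b_k)=X_k-Y_k$, it gives
\[
S_N(0)=-\frac12\sum_k(-1)^{k-1}(X_k-Y_k)+O(1).
\]
The sum $\sum Y_k$ telescopes and is $O(1)$. By \eqref{saw}, $D_N^+=\sup S_N-S_N(0)$ and $D_N^-=S_N(0)-\inf S_N$, and the three formulas follow.
\end{proof}

\section{Proof of mixing of all orders}\label{mixproof}

\begin{proof}[Proof of Theorem \ref{mixthm}]
We may assume that $|\rho|\le1$, that $\|F_j\|\le1$, and that $N$ is large.

(i) Replace each $F_j(a,\cdot)$ by its Fej\'er mean of degree $R=\lceil L^{A+1}\rceil$ in both variables. This changes the product by $O(R^{-1}\log R)=O(L^{-A})$, and does not change $\bar F_j$. Expanding, we obtain at most $(2R+1)^{2m}$ integrals
\[
I=\int\rho\prod_{j=1}^m\varphi_j(a_{k_j})\;e\Big(\sum_{j=1}^m\ell_j\cdot w_{k_j}\Big)\dd\P,
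\]
where $|\varphi_j|\le1$ and $\ell_j\in\Z^2\cap[-R,R]^2$. By \eqref{psi}, the integral with all $\ell_j=0$ equals $\int\rho\dd\P\prod\bar F_j+O(e^{-cg})$. Call an error \emph{negligible} if it is $O(e^{-cL^{1/3}})$. It remains to prove that every other integral is negligible.

(ii) Let $k$ be the largest of the $k_j$ with $\ell_j\ne0$. For $\ell=(\ell',\ell'')$ and any index $n$,
\[
\ell\cdot w_n\equiv(-1)^{n-1}N(\ell'q_{n-1}-\ell''q_n)\alpha\pmod1.
\]
So the exponential in $I$ equals $e(NQ\alpha)$, where the integer $Q$ is determined by $a_1,\dots,a_k$. With $h=\lfloor L^{2/3}\rfloor$, we claim that
\begin{equation}\label{freq}
\tfrac12q_{k-h}\le|Q|\le2mRq_k.
\end{equation}
The upper bound is clear. For the lower bound, consider $y=q_{k-1}/q_k=[0;a_k,\dots,a_1]$. Its convergents $P_n/Q_n$ satisfy $|Q_ny-P_n|=q_{k-n-1}/q_k$, and $Q_h\ge2^{(h-1)/2}>R$. The best approximation property of convergents gives
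\[
|\ell'q_{k-1}-\ell''q_k|\ge q_k|Q_{h-1}y-P_{h-1}|=q_{k-h}\qquad\text{for }0<|\ell'|\le R.
\]
The same bound is trivial if $\ell'=0$ and $\ell''\neq0$. The indices $k_j<k$ are at most $k-g$. By \eqref{cf} they contribute at most $2mR\,2^{-(g-h-1)/2}q_{k-h}\le\frac12q_{k-h}$ to $Q$, which proves \eqref{freq}.

In particular, if $k-h$ and $k$ are regular, then
\begin{equation}\label{echo}
\log(N|Q|)=L+\lambda k+O(L^{2/3})=2\lambda k^*+O(L^{2/3}).
\end{equation}

(iii) Let $n_\pm=\lfloor k^*\pm g/2\rfloor$, so that $k\le n_-$. By admissibility, every $k_j$ is either at most $n_-$ or at least $n_++g/2$. By \eqref{regular} we may insert, at negligible cost, the indicator of the event that $k-h$, $k$ and $n_-$ are regular. We then have to estimate
\[
\int U\,e(NQ\alpha)\,V\dd\P.
\]
Here $|U|,|V|\le1$, the function $U$ depends only on $a_1,\dots,a_{n_-}$ and contains the indicator, and $V$ depends only on digits with index at least $n_++g/2$.

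If $U\ne0$ and $n_+$ is regular, then \eqref{echo} gives
\[
\Big|NQ\Big(\alpha-\frac{p_{n_+}}{q_{n_+}}\Big)\Big|\le\frac{N|Q|}{q_{n_+}^2}\le e^{-\lambda g+O(L^{2/3})}.
\]
So we may replace $e(NQ\alpha)$ by $e(NQp_{n_+}/q_{n_+})$ at negligible cost. The latter depends only on the first $n_+$ digits, and \eqref{psi} allows us to factor out $\int V\dd\P$. After undoing the replacement, we are left with $\int U\,e(NQ\alpha)\dd\P$.

Let $J$ be an interval on which $a_1,\dots,a_{n_-}$ are fixed and $U\neq0$. Both $U$ and $Q$ are constant on $J$, and $\P(J)\gg q_{n_-}^{-2}$. Integration by parts and \eqref{echo} give
\[
\Big|\int_Je(NQ\alpha)\dd\P\Big|\ll\frac1{N|Q|}\ll\P(J)\frac{q_{n_-}^2}{N|Q|}\le\P(J)\,e^{-\lambda g+O(L^{2/3})}.
\]
Summing over $J$ completes the proof.
\end{proof}

\section{Proof of the limit theorem for the discrepancy}\label{mainproof}

\begin{lemma}\label{reducelem}
With probability tending to one, $q_K\le N\le q_{K'}$. Moreover,
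\begin{equation}\label{tail}
\sum_{K<k\le K'}(a_k+1)=o_{\P}(L),\qquad\max_{n\le N}\sum_{k>K}(a_k+1)\{n\beta_k\}=o_{\P}(L),
\end{equation}
and
\begin{equation}\label{reduced}
D_N^+=\sum_{k\le K,\ k\ \odd}X_k+o_{\P}(L),\qquad D_N^-=\sum_{k\le K,\ k\ \even}X_k+o_{\P}(L).
\end{equation}
\end{lemma}
\begin{proof}
The first claim holds when $K$ and $K'$ are regular. The first sum in \eqref{tail} has $O(g)$ terms. With probability $1-O(g/L)$ none of its digits exceeds $L$, and the sum truncated at this level has mean $O(g\log L)$. When $N\le q_{K'}$, the terms with $k>K'$ contribute $O(1)$ to the second sum, by \eqref{cf}. This proves \eqref{tail}.

By Proposition \ref{formula}, \eqref{reduced} will follow once we show that
\begin{equation}\label{alternating}
\sum_{k\le K}(-1)^k\theta_k\theta_{k+1}=o_{\P}(L).
\end{equation}
Let $F$ be a Lipschitz function on $\T^2$ with mean zero, and sum $F(w_k)$ over the $k\le K$ of one parity. By Theorem \ref{mixthm} with $m=2$ and by \eqref{count}, this sum has second moment $O(L^{7/4})$, so it is $o_{\P}(L)$. The function $\{u\}\{v\}$ lies between two Lipschitz functions whose means are arbitrarily close to $\frac14$. Hence each parity class contributes $K/8+o_{\P}(L)$ to $\sum\theta_k\theta_{k+1}$, and \eqref{alternating} follows.
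\end{proof}

We will use the classical integral
\[
\Omega(u):=\int_0^\infty\big(e^{iux}-1-iux\one_{x\le1}\big)\frac{\mathrm{d}x}{x^2}=-\frac\pi2|u|-iu\log|u|+i(1-\gamma)u.
\]
For equal constant weights, the next result is L\'evy's stable law for sums of partial quotients \cite{Levy}.

\begin{proposition}\label{stableprop}
Let $f_+,f_-:\T\to\R$ be Lipschitz, and put $\phi=\frac6{\pi^2}\int(f_++f_-)$. Write $f_k=f_+$ for odd $k$ and $f_k=f_-$ for even $k$, and let
\[
W_N=\frac1L\sum_{k\le K}a_kf_k(\theta_k)-\phi\,(\log L-1).
\]
Then
\[
\int e^{iW_N}\dd\mu\to\exp\Big(\frac6{\pi^2}\int_0^1\big(\Omega(f_+(\theta))+\Omega(f_-(\theta))\big)\dd\theta\Big).
\]
\end{proposition}
\begin{proof}
(i) By approximation in total variation, we may assume that $\mathrm{d}\mu=\rho\dd\P$, where $\rho$ is a bounded function of finitely many partial quotients. Fix $0<\varepsilon<1$, and define
\[
\begin{aligned}
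Z_k&=a_k\one_{a_k\le\varepsilon L}\,f_k(\theta_k)-\int a_1\one_{a_1\le\varepsilon L}\dd\P\int f_k,\\
\Phi_k&=\one_{\varepsilon L<a_k\le L^2}\big(e^{ia_kf_k(\theta_k)/L}-1\big),\\
\Lambda_\varepsilon&=\frac6{\pi^2}\sum_\pm\int_0^1\!\!\int_\varepsilon^\infty\big(e^{ixf_\pm(\theta)}-1\big)\frac{\mathrm{d}x}{x^2}\dd\theta.
\end{aligned}
\]
From $\P(a_1\ge j)=\log(1+1/j)/\log2$ we get $\int a_1\one_{a_1\le y}\dd\P=(\log y-1)/\log2+o(1)$ as $y\to\infty$. Also $K=L/\lambda+O(g)$ and $2\lambda\log2=\pi^2/6$. So on the event $\max_{k\le K}a_k\le L^2$, which has probability $1-O(1/L)$,
\[
e^{iW_N}=\exp\Big(\frac iL\sum_{k\le K}Z_k+i\phi\log\varepsilon+o(1)\Big)\prod_{k\le K}(1+\Phi_k).
\]
The product has modulus one. As $\varepsilon\to0$, the quantity $\Lambda_\varepsilon+i\phi\log\varepsilon$ tends to the exponent in the statement. It is therefore enough to prove
\begin{equation}\tag{Small}
\limsup_{N\to\infty}\int\min\Big(1,\frac1L\Big|\sum_{k\le K}Z_k\Big|\Big)\dd\mu\ll\sqrt\varepsilon
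\end{equation}
and
\begin{equation}\tag{Large}
\lim_{N\to\infty}\int\prod_{k\le K}(1+\Phi_k)\dd\mu=e^{\Lambda_\varepsilon}.
\end{equation}

(ii) As a function of $(a_k,w_k)$, the observable $Z_k$ has norm $O(L)$ and mean $\bar Z_k=0$. It also satisfies $|Z_k|\ll a_k\one_{a_k\le\varepsilon L}+\log L$. Expand $\int(\sum Z_k)^2\dd\P$.
\begin{itemize}
\item The diagonal terms contribute $O(\varepsilon L^2)+o(L^2)$.
\item The admissible pairs contribute $O(1)$, by Theorem \ref{mixthm} with $A=4$.
\item The remaining pairs contribute $O(L^{7/4}\log^2L)$, by \eqref{quasi} and \eqref{count}.
\end{itemize}
Since $\rho$ is bounded, this proves (Small).

(iii) Expand the product in (Large) as $\sum_{m\ge0}I_m$, where
\[
I_m=\sum_{k_1<\dots<k_m\le K}\int\rho\,\Phi_{k_1}\cdots\Phi_{k_m}\dd\P.
\]
We have $|\Phi_k|\le2\cdot\one_{a_k>\varepsilon L}$. By \eqref{quasi}, each summand is $O((C/\varepsilon L)^m)$, and so is $\prod_j\bar\Phi_{k_j}$. In particular $|I_m|\ll(C/\varepsilon)^m/m!$ uniformly in $N$, and we may pass to the limit for each $m$ separately.

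By \eqref{count}, the tuples that are not admissible contribute $O(L^{-1/4})$. For the others we apply Theorem \ref{mixthm}, with $\|\Phi_k\|\ll L$ and $A=2m+1$. Since $\max_k|\bar\Phi_k|\ll1/(\varepsilon L)$, this gives
\[
I_m=\sum_{k_1<\dots<k_m\le K}\ \prod_{j=1}^m\bar\Phi_{k_j}+o(1)=\frac1{m!}\Big(\sum_{k\le K}\bar\Phi_k\Big)^m+o(1).
\]
Finally, $L\,\P(a_1>xL)\to1/(x\log2)$ for every $x>0$, so $\sum_{k\le K}\bar\Phi_k\to\Lambda_\varepsilon$. This proves (Large).
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
Apply Proposition \ref{stableprop} with $f_\pm=\tau_\pm f$, where $f(\theta)=\theta(1-\theta)$. We have $\int f=\frac16$ and $\int f\log f=-\frac5{18}$, so
\[
\frac6{\pi^2}\int_0^1\Omega(\tau f(\theta))\dd\theta=-\frac{|\tau|}{2\pi}-\frac{i\tau}{\pi^2}\log\frac{|\tau|}{2\pi}+\frac{i\tau}{\pi^2}\Big(\frac83-\gamma-\log2\pi\Big).
\]
This is the logarithm of the characteristic function of $\frac1{2\pi}\cS+\frac1{\pi^2}(\frac83-\gamma-\log2\pi)$. The limit in Proposition \ref{stableprop} factors over the two signs, and the centring of each sum is $\pi^{-2}(\log L-1)$. Together with \eqref{reduced}, this proves \eqref{joint}.

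The claim about $D_N^*$ follows by continuity. For \eqref{main}, note that $\cS_1+\cS_2$ has the same law as $2\cS+\frac4\pi\log2$.
\end{proof}

\section{Proofs for running maxima}\label{maxproof}

\subsection{Proof of Theorem \ref{maxthm}}

(i) We first show that $\mathcal{E}_m\le m/4$. Let $v$ solve $(\cL v)_k=\{a_k/2\}$ for $1\le k\le m$, with $v_0=v_{m+1}=0$. Then $u=v+\frac12$ satisfies $\cL u=0$ in $\T$. By \eqref{energy} and the Cauchy--Schwarz inequality,
\[
\sum_ka_kv_k^2\le\frac12\sum_k|v_k|\le\frac{\sqrt m}2\Big(\sum_ka_kv_k^2\Big)^{1/2},
\]
which gives the bound.

Restricting a minimiser to two consecutive blocks shows that $\mathcal{E}_{m+n}(\alpha)\ge\mathcal{E}_m(\alpha)+\mathcal{E}_n(\alpha_m)$. Kingman's theorem \cite{King} and the ergodicity of the Gauss map give $\mathcal{E}_m/m\to\kappa$ almost surely.

(ii) Next we claim that
\begin{equation}\label{maxreduced}
M_N=\frac14\sum_{k\le K}a_k-\mathcal{E}_K+o_{\P}(L).
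\end{equation}
We have $\{u\}(1-\{u\})=\frac14-\|u-\frac12\|^2$, and this function is $1$-Lipschitz on $\T$. For each $n$, the sequence $(n\beta_k)$ competes in the definition of $\mathcal{E}_K$. So the upper bound follows from Proposition \ref{formula} and \eqref{tail}.

For the lower bound let $u$ be a minimiser. Then $u_k\equiv t\beta_k+xd_k$, where $t\in[0,1)$ represents $u_0$ and $x$ represents $u_1-t\alpha$. Choose $0\le n<q_K$ with $\|n\alpha-x\|\le2/q_K$. Since $n\beta_k\equiv d_kn\alpha$, \eqref{cf} gives
\[
\sum_{k\le K}a_k\|u_k-n\beta_k\|\le\sum_{k\le K}a_k\Big(\beta_k+\frac{2q_{k-1}}{q_K}\Big)\le6.
\]
The terms with $k>K$ in the formula for $D_n$ are nonnegative, so $D_n\ge\frac14\sum_{k\le K}a_k-\mathcal{E}_K-O(1)$. As $n\le N$ with probability tending to one, \eqref{maxreduced} follows.

(iii) By (i), $\mathcal{E}_K=\kappa L/\lambda+o_{\P}(L)$. Apply Proposition \ref{stableprop} with $f_+=f_-=\tau/4$. The centring of $\frac1{4L}\sum a_k$ is $\frac3{\pi^2}(\log L-1)$, and the limiting exponent is
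\[
\frac{12}{\pi^2}\,\Omega\Big(\frac\tau4\Big)=-\frac{3|\tau|}{2\pi}-\frac{3i\tau}{\pi^2}\log\frac{3|\tau|}{2\pi}+\frac{3i\tau}{\pi^2}\Big(1-\gamma+\log\frac6\pi\Big).
\]
This gives the stated limit. Joint convergence follows from the choice $f_\pm(\theta)=\tau_\pm\theta(1-\theta)+\tau/4$. \qed

\subsection{Proof of Theorem \ref{localthm}}

Put $z=-r$. In this subsection we redefine
\[
\theta_k=\{d_kz\},\qquad w_k=(\theta_k,\theta_{k+1})=\pm(q_{k-1}z,-q_kz),\qquad X_k=a_k\theta_k(1-\theta_k).
\]
We still have $w_k=T_{a_k}w_{k-1}$. Now $w_k$ is measurable with respect to $\cF_k=\sigma(a_1,\dots,a_k)$, which allows martingale arguments. On the other hand, $z$ may be a Liouville number, and we have no rate of mixing. The two lemmas below take the place of Theorem \ref{mixthm}.

We work with Lebesgue measure, and write $s_k=q_{k-1}/q_k=1/(a_k+s_{k-1})$. On the interval where $a_1,\dots,a_k$ are fixed, $\mathrm{d}\alpha=(q_k+q_{k-1}\alpha_k)^{-2}\dd\alpha_k$. In particular this interval has length $q_k^{-2}(1+s_k)^{-1}$, and
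\begin{equation}\label{cond}
\operatorname{Leb}(a_{k+1}\ge j\mid\cF_k)=\frac{1+s_k}{j+s_k}.
\end{equation}
The pair $(q_{k-1},q_k)$ is coprime, and each pair arises from at most two words $(a_1,\dots,a_k)$. The symbol $\sum'$ denotes a sum over the indices $k\ge1$ of one fixed parity.

\begin{lemma}\label{equilem}
Let $F:[0,1]\times\T^2\to\mathbb{C}$ be continuous, with $\int F(s,w)\dd w=0$ for every $s$. Then $\sum'_{k\le K}F(s_k,w_k)=o_{\P}(L)$.
\end{lemma}
\begin{proof}
By uniform approximation we may assume that $F(s,w)=\varphi(s)e(\ell\cdot w)$, with $\ell\ne0$ and $|\varphi|\le1$. Given $(s,w)$ and an irrational $y$, let $(s^{(j)},w^{(j)})$ be the orbit of $(s,w)$ under the maps $(s,w)\mapsto(1/(a+s),T_aw)$, where $a$ runs through the digits of $y$. Put
\[
G_n(s,w,y)=\frac1n\sum_{j<n}F(s^{(2j)},w^{(2j)}),\qquad\Theta_n(s,w)=\int_0^1|G_n(s,w,y)|^2\dd y.
\]
The function $\Theta_n$ is continuous. A product of a positive even number of the matrices $T_a$ has determinant one and trace at least three, so it does not have the eigenvalue one. Hence the characters $w\mapsto e(\ell\cdot w^{(2j)})$ are pairwise distinct, and $\iint\Theta_n\le1/n$.

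For every continuous $\Theta$ and either choice of sign,
\[
\sum_{q\le N}\frac1{q^2}\sum_{q'=1}^q\Theta\Big(\frac{q'}q,\pm(q'z,-qz)\Big)=L\iint\Theta+o(L).
\]
Indeed, for a Lipschitz function of $s$ times a character of $w$ this follows by partial summation, since $z$ is irrational. The general case follows by approximation. Therefore
\[
\int\sum_{k\ge1:\,q_k\le N}|G_n(s_k,w_k,\alpha_k)|^2\dd\alpha\le\frac{4L}n+o(L).
\]
The sum in the lemma equals $\sum'_{k\le K}G_n(s_k,w_k,\alpha_k)+O(n)$, and $q_K\le N$ with probability tending to one. Apply the Cauchy--Schwarz inequality, and let first $N$ and then $n$ tend to infinity.
\end{proof}

For one particular function we need more cancellation. Let
\[
\chi(x)=\frac16-\{x\}(1-\{x\})=\sum_{l\ge1}\frac{\cos2\pi lx}{\pi^2l^2}.
\]

\begin{lemma}\label{cancellem}
We have $\sum'_{k\le K}(1+s_k)\chi(q_kz)=o_{\P}(L/\log L)$.
\end{lemma}
\begin{proof}
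Put $t_k=(1+s_k)\chi(q_kz)\one_{q_k\le N}$. With probability tending to one, the sum in the lemma differs from $\sum'_kt_k$ by $O(g)$. So it suffices to prove that $\int(\sum'_kt_k)^2\dd\alpha\ll L$. The diagonal terms contribute $O(L)$.

(i) Fix $a_1,\dots,a_j$, and let $J$ be the corresponding interval. Write $(q',q)=(q_{j-1},q_j)$ and $\omega=\max(\|q'z\|,\|qz\|)$. We claim that
\begin{equation}\label{future}
\Big|\int_J\sum_{k>j,\ k-j\ \even}t_k\dd\alpha\Big|\ll\frac{\log(e/\omega)}{q^2}.
\end{equation}
Extensions of the word by a positive even number of digits correspond bijectively to reduced fractions $v/u\in(0,1)$, through $v/u=[0;a_{j+1},\dots,a_k]$. For such an extension, $q_k$ equals $n:=uq+vq'$. So the integral in \eqref{future} is
\[
\sum_{\substack{0<v<u,\ \gcd(u,v)=1\\n\le N}}\frac{\chi(nz)}{n^2}=\frac1{\pi^2}\sum_{\substack{0<v<u\\n\le N\gcd(u,v)}}\frac{\cos2\pi nz}{n^2}.
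\]
Here we inserted the series for $\chi$ and replaced $(lu,lv)$ by $(u,v)$.

Since $uq\le n\le2uq$, the pairs $(u,v)$ with $n$ in a given dyadic range have total weight $\sum n^{-2}\ll q^{-2}$. Replacing the condition $n\le N\gcd(u,v)$ by $n\le N$ therefore costs $O(q^{-2}\sum_ll^{-2}\log2l)=O(q^{-2})$.

In the remaining sum, the terms with $u\le1/\omega$ contribute $O(q^{-2}\log(e/\omega))$. For the others we use partial summation.
\begin{itemize}
\item If $\omega=\|q'z\|$, we sum first over $v$, and get $O(\sum_{u>1/\omega}\omega^{-1}q^{-2}u^{-2})$.
\item If $\omega=\|qz\|$, we sum first over $u$, and get $O(\sum_{v\ge1}\omega^{-1}q^{-2}\max(v,1/\omega)^{-2})$.
\end{itemize}
Both bounds are $O(q^{-2})$, which proves \eqref{future}.

(ii) As $t_j$ is bounded and constant on $J$, it remains to show that $\sum q^{-2}\log(e/\omega)\ll L$, where the sum is over coprime $q'\le q\le N$. Let $\epsilon\le\|z\|$, and suppose that some coprime pair with $q\le y$ has $\omega<\epsilon$. Let $l,l'$ be the integers nearest to $qz$ and $q'z$.

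The points $(q,qz-l)$ and $(q',q'z-l')$ of the unimodular lattice $\{(n,nz-n'):n,n'\in\Z\}$ are linearly independent. Otherwise $q'l=ql'$, so $q$ divides $l$ and $\|z\|<\epsilon$. Thus the box $[-y,y]\times[-\epsilon,\epsilon]$ contains two independent lattice points. By Pick's theorem it contains only $O(\epsilon y)$ lattice points in all.

Hence there are $O(\epsilon^2y^2)$ coprime pairs with $q\le y$ and $\omega<\epsilon$. Summing over dyadic $\epsilon$, we see that each dyadic range of $q$ contributes $O(1)$, with a constant depending on $z$. There are $O(L)$ such ranges.
\end{proof}

\begin{proof}[Proof of Theorem \ref{localthm}]
(i) Let $m\in\{K,K'\}$, and choose $0\le N'<q_m$ with $\|N'\alpha-z\|\le2/q_m$. For $n\le q_m$, the function $S_n$ has slope $n$, and its unit jumps are $(2q_m)^{-1}$-separated. So it varies by $O(1)$ on intervals of length $2/q_m$. By \eqref{saw} and the cocycle identity,
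\[
\Delta_n(r)=S_n(N'\alpha)-S_n(0)+O(1)=S_{N'}(n\alpha)-S_{N'}(0)+O(1).
\]
The points $n\alpha$ are $2q_m^{-1}$-dense, and hence $\max_{n\le q_m}(\pm\Delta_n(r))=D_{N'}^\pm+O(1)$.

Now apply Proposition \ref{formula} to $N'$. The terms with $k>m$ contribute $O(1)$, and $\|N'\beta_k-\theta_k\|\le2q_{k-1}/q_m$. By \eqref{cf}, replacing $\{N'\beta_k\}$ by $\theta_k$ changes $\sum_{k\le m}X_k$ by $O(1)$. The same is true of $\sum_{k\le m}F(w_k)$ for Lipschitz $F$. So Lemma \ref{equilem} and \eqref{tail}, with the approximation used for \eqref{alternating}, show that the terms $Y_k$ contribute $o_{\P}(L)$.

Since $q_K\le N\le q_{K'}$ with probability tending to one, monotonicity in $N$ and \eqref{tail} give
\[
\max_{n\le N}\Delta_n(r)=\sum_{k\le K,\ k\ \odd}X_k+o_{\P}(L),\qquad-\min_{n\le N}\Delta_n(r)=\sum_{k\le K,\ k\ \even}X_k+o_{\P}(L).
\]
As in the proof of Theorem \ref{mainthm}, it remains to verify (Small) and (Large) for the new phases, with $f_\pm=\tau_\pm(\frac16-\chi)$. We may assume that the Lebesgue density $\rho$ of $\mu$ is bounded and $\cF_{k_0}$-measurable, for some $k_0$.

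(ii) The constant part of $f_\pm$ does not involve the phases, so it is covered by step (ii) of the proof of Proposition \ref{stableprop}. It remains to treat $\sum'_{k\le K}a_k\one_{a_k\le\varepsilon L}\,\chi(\theta_k)$, where $\chi(\theta_k)=\chi(q_{k-1}z)$ is $\cF_{k-1}$-measurable. Subtracting from each term its conditional expectation given $\cF_{k-1}$ leaves a martingale with second moment $O(\varepsilon L^2)$.

By \eqref{cond}, the conditional expectation of $a_k\one_{a_k\le\varepsilon L}$ is
\[
(1+s_{k-1})\log(\varepsilon L)+\Gamma(s_{k-1})+o(1),
\]
uniformly, for a continuous function $\Gamma$. After multiplication by $\chi(\theta_k)$ and summation, the first term gives $o_{\P}(L)$ by Lemma \ref{cancellem}. So does the second, by Lemma \ref{equilem}. This proves (Small).

(iii) Let $\hat\Phi_k$ be the conditional expectation of $\Phi_k$ given $\cF_{k-1}$. By \eqref{cond}, uniformly in $k$ and $\alpha$,
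\[
L\hat\Phi_k=(1+s_{k-1})\int_\varepsilon^\infty\big(e^{ixf_k(\theta_k)}-1\big)\frac{\mathrm{d}x}{x^2}+o(1).
\]
By Lemma \ref{equilem}, in the sum over $k$ we may replace the integral by its mean over $\theta_k$. The natural extension of the Gauss map is mixing, so $(s_k)$ is almost surely equidistributed with respect to $\P$ along each parity class. Thus $\sum'_{k\le K}(1+s_k)\sim K/(2\log2)$. It follows that $\sum_{k\le K}\hat\Phi_k\to\Lambda_\varepsilon$ in probability.

Since $|\hat\Phi_k|\ll1/(\varepsilon L)$, the product $\prod_{k_0<k\le K}(1+\hat\Phi_k)$ is bounded away from $0$ and $\infty$, and tends to $e^{\Lambda_\varepsilon}$ in probability. Successive conditioning gives
\[
\int\rho\prod_{k_0<k\le K}\frac{1+\Phi_k}{1+\hat\Phi_k}\dd\alpha=1.
\]
Finally, $|1+\Phi_k|=1$, and $\Phi_k=0$ for all $k\le k_0$ with probability tending to one. Now (Large) follows by bounded convergence, and the proof is complete.
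\end{proof}

\end{document}
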